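\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\setenumerate[1]{label=(\alph*)}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}

\newcommand{\define}[1]{{\textbf{#1}}}
\newcommand{\D}{{\operatorname{D}}}
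\newcommand{\Dc}{\D^{b}_{\coh}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ra}{\rightarrow}
\newcommand{\sira}{\xrightarrow{\sim}}
\newcommand{\ol}[1]{{\overline{#1}}}
\newcommand{\wt}[1]{{\widetilde{#1}}}

\numberwithin{equation}{section}

\title[Saturated derived categories of compact complex manifolds]
{Derived categories of compact complex manifolds: Is every
  cohomological functor of finite type representable?}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  Consider the derived category of complexes with bounded coherent
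  cohomology on a compact complex manifold $X$. We show that every
  cohomological functor of finite type on this category is
  representable if and only if $X$ is Moishezon. This proves a
  conjecture of Bondal and Van den Bergh. If $X$ contains a
  non-Moishezon subvariety of algebraic dimension at most one, we
  build a non-representable functor from locally finite infinite
  direct sums. We also prove that every non-Moishezon compact
  complex variety, K\"ahler or not, contains such a subvariety.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $X$ be a compact connected complex manifold and let $\Dc(X)$ be
the derived category of complexes of $\cO_X$-modules with bounded
coherent cohomology. Each object $P$ defines a cohomological functor
$h=\Hom(-,P)$ which is \define{of finite type}, i.\,e.
\begin{equation*}
  \sum_{i\in\bZ}\dim_\bC h(\Sigma^iA)<\infty
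  \qquad\text{for all $A\in\Dc(X)$.}
\end{equation*}
The category is called \define{saturated} if every cohomological
functor of finite type is of this form. We determine when this
happens:
\begin{equation*}
  \text{$\Dc(X)$ is saturated}
  \quad\Longleftrightarrow\quad
  \text{$X$ is Moishezon}
\end{equation*}
(Theorem~\ref{t:main}). Recall that the Moishezon manifolds are the
compact complex manifolds that come from algebraic spaces.

Let us first say what was known. Saturatedness for smooth projective
varieties goes back to Bondal and Kapranov \cite{BK} and to Bondal
and Van den Bergh \cite{BvdB}; the Moishezon case follows easily.
Bondal and Van den Bergh showed that a compact surface without curves
is not saturated, and they conjectured the above equivalence
\cite[Section~5.6]{BvdB}. Oguiso \cite{Oguiso} treated manifolds of
dimension at least two without proper subvarieties of positive
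dimension. To\"en and Vaqui\'e \cite{TV} proved a dg version of the
conjecture: $X$ is Moishezon if its dg category of perfect complexes
is Morita equivalent to a smooth and proper dg algebra. This
hypothesis is a priori stronger than saturatedness of the
triangulated category, as Bondal and Rosly point out in
\cite[Section~1]{BR}. In particular, it includes the existence of a
generator. Our proof does not use \cite{TV} and gives a new proof of
that theorem.

The conjecture is stated for $\Dc(X)$ in \cite{BR}, whereas
\cite{BvdB} uses $\D^b(\coh(X))$. We prove it for the latter category
as well (Theorem~\ref{t:abelian-version}).

The proof consists of two negative results and an algebraicity
criterion. Write $a(Z)$ for the algebraic dimension of a subvariety
$Z\subset X$.

The first negative result is that $\Dc(X)$ is not saturated if $X$
contains a subvariety $Z$ with $a(Z)=0<\dim Z$
(Theorem~\ref{t:adim-zero}).

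The second negative result is the same conclusion for
$a(Z)=1<\dim Z$ (Theorem~\ref{t:adim-one}). It applies, for example,
to all non-algebraic elliptic surfaces. Here $Z$ is fibered over a
curve, up to modification. The functor we construct behaves like a
multisection of this fibration, but its support is a union of pieces
of transcendental discs.

The criterion says that a compact complex variety $Z$ with
$a(Z)\geq2$ is Moishezon as soon as all its subvarieties of
codimension one are (Theorem~\ref{t:criterion}). Hence one of the two
negative results applies to every non-Moishezon manifold. In the
K\"ahler case the criterion follows from a theorem of Campana
\cite{Campana}. In general we prove it by a variant of the
infinitesimal proof of the Noether--Lefschetz theorem
\cite{CGGH,Green}.\bigskip

The idea behind both negative results comes from Positselski and
Schn\"urer \cite[Theorem~3.1]{PS}. They form an infinite direct sum of
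finite complexes of modules such that each cohomological degree sees
only finitely many summands. The sum is then quasi-isomorphic to the
product and has finitely generated cohomology. Reduction modulo the
radical shows that it is nevertheless not isomorphic to a complex of
finitely generated modules. We let the objects of $\Dc(X)$ play the
role of the cohomological degrees, and we use two families of
summands.

The first family is indexed by the simple objects in the category of
coherent sheaves on $Z$ modulo torsion, and consists of their
injective hulls. Its sum is an exact functor to finite-dimensional
vector spaces over the field $\bC(Z)$. This is all we need if
$a(Z)=0$. If $a(Z)=1$, there is a second family, consisting of
skyscraper sheaves indexed by the points of the base curve. Its sum
and product agree on torsion sheaves. We glue the two families along
the ad\`eles of the curve. In both cases, evaluation on residue
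fields shows that the resulting functor is not representable.

\section{Notation and Preliminaries}
\label{sec:preliminaries}

A \define{variety} is an irreducible reduced compact complex space.
Subvarieties are closed, and compact manifolds are assumed to be
connected. The field $\bC(Z)$ of meromorphic functions on a variety
$Z$ is finitely generated over $\bC$, of transcendence degree
$a(Z)\leq\dim Z$. The variety is \define{Moishezon} if equality holds.

We freely use resolution of singularities, Grauert's theorems on
direct images, and the following standard facts (see e.\,g.\
\cite{Ueno}). Curves are Moishezon, and so are images of Moishezon
varieties. A smooth Moishezon surface is projective. A compact
manifold is Moishezon if and only if it carries a big line bundle. A
Moishezon manifold has a modification which is a projective manifold.
Therefore its Hodge-to-de Rham spectral sequence degenerates, and
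bigness of a line bundle on it depends only on the first Chern class.

Let $X$ be a compact complex manifold and let $\D(X)$ be the derived
category of all $\cO_X$-modules. The objects of $\Dc(X)$ are the
perfect complexes, so derived pullback along a holomorphic map of
compact manifolds preserves $\Dc$. The category $\Dc(X)$ is
idempotent-complete, and its representable functors are of finite
type.

By a \define{cohomological functor} we mean a $\bC$-linear
contravariant functor to vector spaces that takes triangles to long
exact sequences. Write $\bC_x$ for the skyscraper sheaf at $x\in X$.
The \define{support} of a cohomological functor $h$ on $\Dc(X)$ is
\begin{equation*}
  \Supp h=\{x\in X\mid h(\Sigma^i\bC_x)\neq0
  \text{ for some $i\in\bZ$}\}.
\end{equation*}

\begin{lemma}
  \label{l:support}
  The support of a non-zero representable functor on $\Dc(X)$ is a
  non-empty closed analytic subset of $X$.
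\end{lemma}

\begin{proof}
  Let $h=\Hom(-,P)$. Represent the stalk $P_x$ by a minimal finite
  complex of free $\cO_{X,x}$-modules. The Koszul resolution shows
  that $\RHom(\bC_x,P)$ is a shift of the reduction of this complex
  modulo the maximal ideal. The differential of the reduction is
  zero. Hence $x\in\Supp h$ if and only if $P_x\neq0$, and $\Supp h$
  is the union of the supports of the sheaves $\HH^i(P)$.
\end{proof}

Let $Z$ be a variety and put $K=\bC(Z)$. We denote by $\cC(Z)$ the
Serre quotient of $\coh(Z)$ by the subcategory of torsion sheaves. A
morphism $G\ra G'$ in $\cC(Z)$ is a global meromorphic section of
$\sHom(G,G')$. In particular, $\cC(Z)$ is $K$-linear and
$\End(\cO_Z)=K$. Pullback along a modification $W\ra Z$ is an
equivalence $\cC(Z)\sira\cC(W)$.

The rank is additive and is positive on non-zero objects of $\cC(Z)$.
So all objects have finite length and $\cO_Z$ is simple. It follows
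that $\dim_K\Hom(\cO_Z,G)\leq\rk G$. Applying this to $\sHom(G,G')$
shows that all morphism spaces of $\cC(Z)$ are finite-dimensional
over $K$.

Put $\cC=\cC(Z)$. The category $\Ind(\cC)$ of left exact contravariant
functors from $\cC$ to abelian groups is a locally noetherian
Grothendieck category whose noetherian objects form $\cC$
\cite[Section~II.4]{Gabriel}. The values of these functors are
naturally $K$-vector spaces. By Baer's criterion (see e.\,g.\
\cite[Section~5]{PS}), the injective objects of $\Ind(\cC)$ are
precisely the exact functors. For a simple object $S\in\cC$, let
$\omega_S\in\Ind(\cC)$ be its injective hull. Below, $S$ runs through
representatives of the isomorphism classes of simple objects.

\begin{proposition}
  \label{p:sum-of-hulls}
  Let $(n_S)$ be any family of natural numbers and put
  $\omega=\bigoplus_S\omega_S^{\oplus n_S}$.
  \begin{enumerate}
  \item
    \label{enum:sum=product}
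    The canonical map $\omega\ra\prod_S\omega_S^{\oplus n_S}$ is an
    isomorphism, and $\omega$ is an exact functor with values in
    finite-dimensional $K$-vector spaces.
  \item
    \label{enum:K-structure}
    Let $R$ be a commutative $K$-algebra and let $\Phi$ be a
    $K$-linear exact contravariant functor from $\cC$ to $R$-modules.
    Assume that $\Phi(S)$ is a free right $\End(S)\otimes_KR$-module
    of rank $n_S$, for each $S$. Then $\Phi\cong\omega\otimes_KR$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  \ref{enum:sum=product}
  We have $\omega_S(S)=\End(S)$ and $\omega_S(S')=0$ for simple
  $S'\not\cong S$. By exactness, $\dim_K\omega_S(G)$ is
  $\dim_K\End(S)$ times the multiplicity of $S$ as a composition
  factor of $G$. For fixed $G$ this number is finite, and it is zero
  for almost all $S$.

  \ref{enum:K-structure}
  A basis of $\Phi(S)=\Hom_{\Ind(\cC)}(S,\Phi)$ defines a morphism
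  $S^{\oplus n_S}\ra\Phi$. It extends to $\omega_S^{\oplus n_S}$
  because $\Phi$ is injective. Together these extensions give a
  morphism $\omega\ra\Phi$, and hence a morphism
  $\omega\otimes_KR\ra\Phi$ of exact functors. By construction it is
  bijective on simple objects. Induction on the length finishes the
  proof.
\end{proof}

\section{First negative result}
\label{sec:first-negative}

\begin{theorem}
  \label{t:adim-zero}
  Let $X$ be a compact complex manifold containing a subvariety $Z$
  with $a(Z)=0<\dim Z$. Then there is a non-zero cohomological functor
  of finite type on $\Dc(X)$ with empty support. In particular,
  $\Dc(X)$ is not saturated.
\end{theorem}

\begin{proof}
  Let $W\ra Z$ be a resolution and let $p\colon W\ra X$ be the induced
  map. Consider the functor $\omega=\bigoplus_S\omega_S$ on $\cC(W)$
  and put
  \begin{equation}
    \label{eq:h-adim-zero}
    h(A)=\omega\big(\HH^0(Lp^*A)\big).
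  \end{equation}
  Since $\bC(W)=\bC$ and $Lp^*A$ is bounded,
  Proposition~\ref{p:sum-of-hulls}\ref{enum:sum=product} shows that
  $h$ is cohomological of finite type. We have
  $h(\cO_X)=\omega(\cO_W)\neq0$. The cohomology sheaves of
  $Lp^*\bC_x$ are torsion because $p$ is not constant. So $\Supp h$ is
  empty, and $h$ is not representable by Lemma~\ref{l:support}.
\end{proof}

\section{Second negative result}
\label{sec:second-negative}

If $a(Z)>0$, the values of \eqref{eq:h-adim-zero} are no longer
finite-dimensional over $\bC$. For $a(Z)=1$ we will regard vector
spaces over $\bC(Z)$ as generic fibers of vector bundles on a curve,
and take the cohomology of these bundles. This needs two lemmas.

\begin{lemma}
  \label{l:dense-curve}
  Let $W$ be a compact complex manifold and let $w\in W$. There is a
  holomorphic map $\sigma$ from the strip
  $\{z\in\bC\mid|\operatorname{Im}z|<1\}$ to $W$ such that
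  $\sigma(0)=w$ and such that $\sigma^{-1}(V)$ is discrete for every
  closed analytic subset $V\subsetneq W$.
\end{lemma}

\begin{proof}
  Let $n=\dim W$ and choose real numbers $\lambda_1,\dots,\lambda_n$
  that are linearly independent over $\bQ$. In a chart centered at $w$
  put
  \begin{equation*}
    \sigma(z)=\varepsilon\,
    \big(e^{i\lambda_1z}-1,\dots,e^{i\lambda_nz}-1\big)
  \end{equation*}
  with $\varepsilon>0$ small. If $\sigma^{-1}(V)$ is not discrete, it
  is the whole strip. Then $V$ contains the closure of $\sigma(\bR)$.
  By Kronecker's theorem this closure is a totally real torus of real
  dimension $n$. A holomorphic function vanishing on an open piece of
  this torus vanishes near it. Hence $V=W$.
\end{proof}

The second lemma is a standard use of Brown representability, as in
the construction of pure-injective objects in \cite{Krause}.

\begin{lemma}
  \label{l:fiber}
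  Let $W$ be a compact complex manifold and let $N\in\D(W)$. Let
  $K\supset\bC$ be a field, $V$ a $K$-vector space, and $g$ a
  covariant $\bC$-linear homological functor from $\Dc(W)$ to
  $K$-vector spaces. Let
  \begin{equation*}
    \alpha_A\colon\Hom_{\D(W)}(A,N)\ra\Hom_K(g(A),V)
  \end{equation*}
  be natural in $A\in\Dc(W)$. Then there is a cohomological functor
  $h$ on $\Dc(W)$ with exact sequences
  \begin{equation*}
    0\ra\coker\alpha_{\Sigma A}\ra h(A)\ra\ker\alpha_A\ra0.
  \end{equation*}
\end{lemma}

\begin{proof}
  Choose h-injective representatives of the isomorphism classes of
  objects of $\Dc(W)$. They form a small dg category. Let
  $\mathcal{T}$ be the derived category of right dg modules over it.
  Then $\mathcal{T}$ is compactly generated and its compact objects
  form $\Dc(W)$ \cite{Keller}. We may assume that $N$ is h-injective.
  The dg module $N'=\Hom^\bullet(-,N)$ then satisfies
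  $\Hom_\mathcal{T}(A,N')=\Hom_{\D(W)}(A,N)$ for compact $A$.

  For $T\in\mathcal{T}$ put $\ol{g}(T)=\colim_{A\ra T}g(A)$, where $A$
  runs through compact objects. This extends $g$ to a homological
  functor that preserves coproducts \cite[Section~2]{Krause}. By Brown
  representability \cite[Theorem~3.1]{Neeman}, the functor
  $\Hom_K(\ol{g}(-),V)$ is represented by an object $J\in\mathcal{T}$.
  By the definition of $\ol{g}$, the transformation $\alpha$ is an
  element of $\Hom_K(\ol{g}(N'),V)$, so it is induced by a morphism
  $N'\ra J$. Complete this morphism to a triangle
  $Q\ra N'\ra J\ra\Sigma Q$ and put $h=\Hom_\mathcal{T}(-,Q)$.
\end{proof}

\begin{theorem}
  \label{t:adim-one}
  Let $X$ be a compact complex manifold containing a subvariety $Z$
  with $a(Z)=1<\dim Z$. Then there is a cohomological functor of
  finite type on $\Dc(X)$ whose support is not a closed analytic
  subset. In particular, $\Dc(X)$ is not saturated.
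\end{theorem}

\begin{proof}
  The field $K=\bC(Z)$ is the function field of a smooth projective
  curve $C$. Choose a resolution $W\ra Z$ on which the meromorphic map
  to $C$ becomes a holomorphic map $f\colon W\ra C$. Let
  $p\colon W\ra X$ be the induced map. For $c\in C$ let $\cO_c$ be the
  analytic local ring of $C$ at $c$ and let $K_c$ be its field of
  fractions.

  \smallskip\noindent\emph{Step 1. Marked points.}
  Apply Lemma~\ref{l:dense-curve} to a point in each fiber of $f$. The
  compositions $f\circ\sigma$ are not constant. Restrict them to small
  discs around $0$ that are relatively compact in the strip. Since $C$
  is compact, we obtain finitely many holomorphic discs
  $\sigma_j\colon\Delta_j\ra W$ such that $f\circ\sigma_j$ is a finite
  map of some degree $e_j$ onto an open set $U_j\subset C$, and such
  that the $U_j$ cover $C$. Let $d$ be the product of the $e_j$.

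  For each $c\in C$ choose an index $j(c)$ with $c\in U_{j(c)}$. The
  \define{marked points} over $c$ are the points $z\in\Delta_{j(c)}$
  that map to $c$. For such a point put $w(z)=\sigma_{j(c)}(z)$, and
  let $\cO_z$ be the local ring of the disc at $z$. It is an algebra
  over $\cO_{W,w(z)}$. The sum of the $\cO_z$ over the marked points
  over $c$ is a free $\cO_c$-module of rank $e_{j(c)}$. By
  Lemma~\ref{l:dense-curve}, every closed analytic subset
  $V\subsetneq W$ has the following property.
  \begin{enumerate}[label=($\star$)]
  \item
    \label{enum:generic}
    The ideal of $V$ has non-zero image in $\cO_z$ for every marked
    point $z$, and $w(z)\notin V$ for all but finitely many marked
    points $z$.
  \end{enumerate}

  \smallskip\noindent\emph{Step 2. A product of skyscraper sheaves.}
  For each marked point $z$ over $c$ take $d/e_{j(c)}$ copies of the
  skyscraper sheaf at $w(z)$ with stalk $\cO_z$. Let $N_c$ be the sum
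  of these finitely many $\cO_W$-modules. For $A\in\Dc(W)$ put
  \begin{equation*}
    E_c(A)=\Hom_{\D(W)}(A,N_c)
    =\bigoplus_{z\text{ over }c}
    \HH^0\big(\RHom_{\cO_{W,w(z)}}(A_{w(z)},\cO_z)\big)^{\oplus
      d/e_{j(c)}}.
  \end{equation*}
  This is a finitely generated $\cO_c$-module. Let $N$ be the product
  of all $N_c$ in $\D(W)$ and put
  \begin{equation*}
    E(A)=\Hom_{\D(W)}(A,N)=\prod_{c\in C}E_c(A).
  \end{equation*}
  This is a module over $\bO=\prod_{c\in C}\cO_c$. We note three
  properties.
  \begin{enumerate}[label=(\roman*)]
  \item
    \label{enum:E-bounded}
    $E(\Sigma^iA)=0$ for $|i|\gg0$.
  \item
    \label{enum:E-free}
    If $G$ is a coherent sheaf, each $E_c(G)$ is free of rank
    $d\rk G$. So $E(G)$ is a free $\bO$-module of this rank.
  \item
    \label{enum:E-H0}
    The natural map $E_c(A)\ra E_c(\HH^0(A))$ has kernel and cokernel
    of finite length for all $c$, and it is bijective for almost all
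    $c$.
  \end{enumerate}
  Property~\ref{enum:E-bounded} holds because $A$ is perfect and $W$
  is compact. For the other two, apply \ref{enum:generic} to the set
  where some cohomology sheaf of $A$ is not locally free. It shows
  that the modules $\HH^i(A)_{w(z)}$ are free for almost all $z$, and
  that for every $z$ they become free after localization at the kernel
  of $\cO_{W,w(z)}\ra\cO_z$. A bounded complex with free cohomology is
  the sum of its shifted cohomology modules. This gives
  \ref{enum:E-H0} and the rank in \ref{enum:E-free}. Finally, $E_c(G)$
  is torsion-free and hence free.

  In particular, $\bigoplus_cE_c(A)=\prod_cE_c(A)$ is
  finite-dimensional if $\HH^0(A)$ is torsion.

  \smallskip\noindent\emph{Step 3. A $K$-structure.}
  Let $\bA\subset\prod_cK_c$ be the ring of ad\`eles, i.\,e.\ of
  families with almost all components in $\cO_c$. It contains $K$. It
  is the localization of $\bO$ at the elements whose components are
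  all non-zero and almost all invertible. For a coherent sheaf $G$ put
  \begin{equation*}
    \Phi(G)=E(G)\otimes_\bO\bA.
  \end{equation*}
  This is the restricted product of the vector spaces
  $\Phi_c(G)=E_c(G)\otimes_{\cO_c}K_c$ with respect to the lattices
  $E_c(G)$. By \ref{enum:E-H0} we have
  $E(\Sigma^iG)\otimes_\bO\bA=0$ for $i\neq0$, so $\Phi$ is exact. By
  \ref{enum:E-free} it vanishes on torsion sheaves. It therefore
  defines an exact functor on $\cC(W)$. This functor is $K$-linear,
  because a function on $C$ acts on $\Phi_c(G)$ through its pullback
  along $f\circ\sigma_{j(c)}$.

  We check the hypothesis of
  Proposition~\ref{p:sum-of-hulls}\ref{enum:K-structure}. Let $S$ be
  simple. Then $\End(S)$ is a finite-dimensional division algebra over
  $K$. By Tsen's theorem it is a field, say $K[u]=K[t]/(\mu)$ with
  $\mu$ monic, irreducible and separable. The coefficients of the
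  characteristic polynomial of the meromorphic endomorphism $u$ of $S$
  are meromorphic functions on $W$, so they lie in $K$. Hence this
  polynomial is a power $\mu^k$. The characteristic polynomial of $u$
  on the $K_c$-vector space $\Phi_c(S)$ is then $\mu^{kd}$. Since
  $\mu$ is separable, $\Phi_c(S)$ is free of rank $kd$ over
  $K_c[t]/(\mu)$.

  For almost all $c$, the polynomial $\mu$ has coefficients in $\cO_c$
  and invertible discriminant, and $u$ preserves $E_c(S)$ by
  \ref{enum:generic}. For these $c$ the ring $\cO_c[t]/(\mu)$ is a
  product of copies of $\cO_c$, so $E_c(S)$ is free of rank $kd$ over
  it. Choose a basis of $E_c(S)$ for these $c$ and a basis of
  $\Phi_c(S)$ for the others. Together they form a basis of $\Phi(S)$
  over $\bA[t]/(\mu)=\End(S)\otimes_K\bA$.

  Proposition~\ref{p:sum-of-hulls} now gives an exact functor $\omega$
  from $\cC(W)$ to finite-dimensional $K$-vector spaces and an
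  isomorphism $\Phi\cong\omega\otimes_K\bA$.

  \smallskip\noindent\emph{Step 4. Gluing.}
  For $A\in\Dc(W)$ put $G=\HH^0(A)$ and consider the composition
  \begin{equation*}
    \alpha_A\colon E(A)\ra E(G)\subset\Phi(G)\cong
    \omega(G)\otimes_K\bA\ra\omega(G)\otimes_K(\bA/K).
  \end{equation*}
  We claim that its kernel and cokernel are finite-dimensional over
  $\bC$. For the map $E(A)\ra E(G)$ this is \ref{enum:E-H0}. A basis
  of $\omega(G)$ identifies $\Phi(G)$ with $\bA^m$. By
  \ref{enum:E-free} it identifies $E(G)$ with $\gamma\bO^m$ for some
  $\gamma\in\GL_m(\bA)$. The intersection of $\gamma\bO^m$ and $\bO^m$
  has finite codimension in both. Finally, the kernel and cokernel of
  $\bO\ra\bA/K$ are $\HH^0(C,\cO_C)$ and $\HH^1(C,\cO_C)$, by Weil's
  description of the cohomology of a curve \cite[Chapter~II]{Serre}.
  This proves the claim.

  Apply Lemma~\ref{l:fiber} with $V=\bA/K$ and with $g(A)$ the
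  $K$-dual of $\omega(\HH^0(A))$. We obtain a cohomological functor
  $h_W$ on $\Dc(W)$. It is of finite type by the claim and
  \ref{enum:E-bounded}. If all cohomology sheaves of $A$ are torsion,
  then $h_W(A)\cong E(A)$. Put $h=h_W\circ Lp^*$. This is a
  cohomological functor of finite type on $\Dc(X)$.

  \smallskip\noindent\emph{Step 5. The support.}
  The complex $Lp^*\bC_x$ has support $p^{-1}(x)\neq W$. So
  $h(\Sigma^i\bC_x)\cong E(\Sigma^iLp^*\bC_x)$. A non-zero minimal
  complex of free modules stays non-zero and minimal under dualizing
  and under local homomorphisms. It follows that
  \begin{equation}
    \label{eq:support}
    \Supp h=\{p(w(z))\mid\text{$z$ is a marked point}\}.
  \end{equation}
  This subset of $Z$ is covered by the images of finitely many discs.
  Since $\dim Z\geq2$, it is not all of $Z$. If it were closed and
  analytic, its preimage would be a closed analytic subset
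  $V\subsetneq W$ containing $w(z)$ for each of the infinitely many
  marked points. This contradicts \ref{enum:generic}. By
  Lemma~\ref{l:support}, $h$ is not representable.
\end{proof}

\section{An algebraicity criterion and the main result}
\label{sec:criterion}

\begin{theorem}
  \label{t:criterion}
  Let $Z$ be a variety with $a(Z)\geq2$. If all subvarieties of
  codimension one in $Z$ are Moishezon, then $Z$ is Moishezon.
\end{theorem}

\begin{remark}
  The hypotheses imply that two general points of $Z$ lie on a common
  curve. If $Z$ is bimeromorphic to a K\"ahler manifold, this already
  forces $Z$ to be Moishezon \cite{Campana}. In general it does not,
  as twistor spaces show. We will use line bundles instead of curves.
\end{remark}

\begin{proof}
  We may assume that $r=\dim Z-2$ is positive. Two algebraically
  independent meromorphic functions define a surjection from a
  resolution of $Z$ to $\bP^2$. Take its Stein factorization, apply
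  Hironaka's flattening theorem \cite{Hironaka}, and resolve first the
  base and then the total space. This yields modifications
  $W\ra\ol{W}\ra Z$ and a surjection $\ol{W}\ra Y$ onto a smooth
  projective surface with the following properties: $W$ is smooth, all
  fibers of $\ol{W}\ra Y$ have dimension $r$, and the composition
  $f\colon W\ra Y$ has connected fibers. For $S\ra Y$ we write
  $W_S=W\times_YS$.

  The preimages of general curves in $Y$ carry big line bundles. Our
  aim is to modify these bundles so that their restriction to a fiber
  $W_y$ does not depend on the curve through $y$.

  \smallskip\noindent\emph{Step 1. A linear system.}
  Let $\cG$ be the double dual of $R^1f_*\cO_W$. It is locally free,
  and $R^1f_*\cO_W\ra\cG$ is surjective outside a finite set. Put
  $\Gamma=\HH^0(Y,\cG)$ and $\cE=\cG^\vee\otimes\Omega^2_Y$. Let $H$
  be a high power of a very ample line bundle on $Y$. Write
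  $\mathcal{F}(k)=\mathcal{F}\otimes H^{\otimes k}$ and
  $\Lambda=\HH^0(Y,H)$. By Castelnuovo--Mumford regularity we may
  assume that, for all $k\geq1$ and $i\geq1$,
  \begin{equation}
    \label{eq:regularity}
    \HH^i(Y,\cE(k))=0
    \quad\text{and}\quad
    \Lambda\otimes\HH^0(Y,\cE(k))\ra\HH^0(Y,\cE(k+1))
    \text{ is onto.}
  \end{equation}

  For $b\in\Lambda$ let $C_b\subset Y$ be its zero locus and put
  $W_b=W_{C_b}$. By the theorems of Bertini and Chow there is a dense
  Zariski open subset $B\subset\Lambda$ such that, for all $b\in B$,
  the curve $C_b$ is smooth and avoids the above finite set, and $W_b$
  is smooth and not contained in the exceptional locus of $W\ra Z$.
  Then $W_b$ is connected and bimeromorphic to a subvariety of
  codimension one in $Z$. So it is a Moishezon manifold.

  Let $\wt{B}\ra B$ be the universal covering and put
  \begin{equation*}
    I=\{(y,b)\in Y\times\wt{B}\mid y\in C_b\}.
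  \end{equation*}
  Let $M$ be the kernel of $\Lambda\otimes\cO_Y\ra H$. Then $I$ is a
  covering of a Zariski open subset of the total space of $M$. So the
  projection $q\colon I\ra Y$ is a submersion with relative tangent
  bundle $q^*M$. Its image $Y'$ is Zariski open and contains an ample
  curve. Hence $Y\setminus Y'$ is finite.

  The general fiber of $q$ is connected. Indeed, by Zariski's theorem,
  $\pi_1(\ell\cap B)\ra\pi_1(B)$ is surjective for a general affine
  line $\ell=\{b_0+tb_1\}$ in $\Lambda$. The triples $(y,b_0,b_1)$ with
  $b_0(y)=b_1(y)=0$ form a vector bundle over $Y$. It maps onto
  $\Lambda^2$, because two ample curves meet. So for general $y$ the
  hyperplane $M_y\subset\Lambda$ contains such a line $\ell$. Then
  $M_y\cap B$ is connected and its fundamental group maps onto
  $\pi_1(B)$. Therefore its preimage $q^{-1}(y)$ in $\wt{B}$ is
  connected.

  Fix a dense Zariski open subset $Y^\circ\subset Y'$ over which $q$
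  has connected fibers, $f$ is a submersion, and $\cG$ is the vector
  bundle with fibers $\HH^1(W_y,\cO)$.

  \smallskip\noindent\emph{Step 2. Relative differential forms.}
  Let $V\subset\wt{B}$ be open and let $I_V\subset I$ be its preimage.
  Pullback of forms defines maps
  \begin{equation*}
    \rho^i\colon\Omega^i(V)\otimes\Gamma\ra
    \HH^0(I_V,\Omega^i_{I/Y}\otimes q^*\cG)
  \end{equation*}
  which take $d$ to the relative differential $d_{I/Y}$. We claim that
  $\rho^0$ and $\rho^1$ are bijective and that $\rho^2$ is injective.
  By Grauert's base change theorem for $I_V\ra V$, it suffices to
  prove the same assertions for the maps
  \begin{equation}
    \label{eq:fiberwise}
    \textstyle\bigwedge^i\Lambda^\vee\otimes\Gamma\ra
    \HH^0(C,\bigwedge^iM^\vee\otimes\cG),
    \qquad C=C_b,\ b\in B.
  \end{equation}

  Serre duality and \eqref{eq:regularity} give
  $\HH^i(Y,\cG(-k))=0$ for $i\leq1$ and $k\geq1$. Hence
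  $\HH^0(C,\cG)=\Gamma$ and $\HH^0(C,\cG(-1))=0$. This settles $i=0$.
  Next consider the exact sequence
  \begin{equation*}
    0\ra H^{-1}\ra\Lambda^\vee\otimes\cO_Y\ra M^\vee\ra0.
  \end{equation*}
  For $k\geq0$ the map
  $\HH^1(C,\cG(-k-1))\ra\Lambda^\vee\otimes\HH^1(C,\cG(-k))$ is Serre
  dual to
  \begin{equation*}
    \Lambda\otimes\HH^0(C,\cE(k+1))\ra\HH^0(C,\cE(k+2)).
  \end{equation*}
  By \eqref{eq:regularity}, sections of $\cE(k+2)$ on $C$ extend to
  $Y$, and the last map is onto. So the map on $\HH^1$ is injective,
  and
  \begin{equation*}
    \Lambda^\vee\otimes\HH^0(C,\cG(-k))\ra
    \HH^0(C,M^\vee\otimes\cG(-k))
  \end{equation*}
  is onto, with kernel $\HH^0(C,\cG(-k-1))$. For $k=0$ this settles
  $i=1$. For $k=1$ it gives $\HH^0(C,M^\vee\otimes\cG(-1))=0$. This
  group is the kernel of \eqref{eq:fiberwise} for $i=2$, by the exact
  sequence
  \begin{equation*}
    \textstyle
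    0\ra M^\vee(-1)\ra\bigwedge^2\Lambda^\vee\otimes\cO_Y\ra
    \bigwedge^2M^\vee\ra0.
  \end{equation*}
  The claim is proved.

  \smallskip\noindent\emph{Step 3. Families of line bundles.}
  Let $S$ be an open subset of $I$ or of $Y'$. In both cases write
  $q\colon S\ra Y'$ for the projection. A \define{family} on $S$ is a
  rule $L$ that assigns to each $s\in q^{-1}(Y^\circ)$ an element
  $L_s\in\Pic(W_{q(s)})$ and that is induced, in a neighborhood $S'$
  of any point of $S$, by a line bundle on $W_{S'}$. Note that the
  last condition is also imposed at points outside $q^{-1}(Y^\circ)$.
  Families form a sheaf of groups, which we write multiplicatively.

  Formation of $R^1f_*\cO$ commutes with the smooth base change $q$,
  and $R^1f_*\cO_W\ra\cG$ is onto over $Y'$. So a section $\gamma$ of
  $q^*\cG$ lifts locally to $\HH^1(W_{S'},\cO)$ and defines a family
  $\exp\gamma$ by the exponential sequence.

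  Every family $L$ is locally of the form $q^*L_0\cdot\exp\gamma$,
  where $L_0$ is a family on an open subset of $Y'$. Indeed, locally
  $S=U\times T$ with $U\subset Y'$ open and $T$ a ball. A line bundle
  on $W_U\times T$ has the same first Chern class as the pullback of
  its restriction to $W_U\times\{0\}$, so the two differ by an
  exponential. We define
  \begin{equation*}
    \delta L=d_{S/Y}\gamma\in\HH^0(S,\Omega^1_{S/Y}\otimes q^*\cG).
  \end{equation*}
  This is independent of the choices: if $\exp\gamma$ is constant
  along the fibers of $q$ over $Y^\circ$, then $\gamma$ is locally
  constant along them, because $\HH^1(W_y,\cO)\ra\Pic(W_y)$ has
  countable kernel. Clearly $\delta$ is a homomorphism and
  $d_{S/Y}\delta L=0$. If $\delta L=0$, then $L$ is locally a pullback
  from $Y'$.

  \smallskip\noindent\emph{Step 4. A family on $I$ with $\delta L=0$.}
  The projection $\pi\colon W_I\ra\wt{B}$ is a proper submersion with
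  fibers $W_b$. The Betti numbers of the fibers are constant and their
  Hodge-to-de Rham spectral sequences degenerate. By semicontinuity
  their Hodge numbers are constant. So $R^2\pi_*\cO$ is the vector
  bundle with fibers $\HH^2(W_b,\cO)$.

  The sheaf $R^2\pi_*\bZ$ is constant with countable stalks, and every
  $W_b$ carries a big line bundle. By Baire's theorem there are a
  section $\lambda$ of $R^2\pi_*\bZ$ and a non-meager subset
  $\Theta\subset\wt{B}$ such that $\lambda(b)$ is the class of a big
  line bundle for all $b\in\Theta$. The image of $\lambda$ in
  $R^2\pi_*\cO$ vanishes on $\Theta$, hence everywhere. Therefore, for
  every ball $V\subset\wt{B}$, there is a line bundle $\cL_V$ on
  $\pi^{-1}(V)$ with first Chern class $\lambda$.

  Regard $\cL_V$ as a family on $I_V$. By Step~2 we have
  $\delta\cL_V=\rho^1(\theta)$ for some $\Gamma$-valued one-form
  $\theta$ on $V$. Since $\rho^2(d\theta)=0$, this form is closed.
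  Write $\theta=d\psi_V$ with $\psi_V\colon V\ra\Gamma$ holomorphic.
  Then the family $L_V=\cL_V\cdot\exp(-\psi_V)$ satisfies
  $\delta L_V=0$.

  Over a ball contained in $V\cap V'$, the quotient $L_V/L_{V'}$ is
  the exponential of a section of $q^*\cG$. Since $\rho^0$ is
  bijective, it equals $\exp\psi$ for a holomorphic $\Gamma$-valued
  function $\psi$ on the ball. Since $\rho^1$ is injective, $\psi$ is
  constant. Let $\Gamma_0\subset\Gamma$ be the subgroup of elements
  whose exponential is trivial on all of $Y^\circ$. The constant
  $\psi$ is unique modulo $\Gamma_0$. Indeed, suppose that the
  exponential of an element of $\Gamma$ is trivial on a non-empty open
  subset of $Y^\circ$. By Baire's theorem this element agrees on a
  smaller open set with a section of the local system $R^1f_*\bZ$.
  Analytic continuation along paths in $Y^\circ$ shows that it lies in
  $\Gamma_0$.

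  So the quotients $L_V/L_{V'}$ define a \v{C}ech cocycle on $\wt{B}$
  with values in the constant sheaf $\Gamma/\Gamma_0$. It is a
  coboundary because $\wt{B}$ is simply connected. After adding
  constants to the $\psi_V$, the $L_V$ glue to a family $L$ on $I$. It
  satisfies $\delta L=0$, and $c_1(L_{(y,b)})$ is the restriction of
  $\lambda(b)$ to $W_y$.

  \smallskip\noindent\emph{Step 5. Descent.}
  The family $L$ is locally a pullback from $Y'$, and the fibers of
  $q$ over $Y^\circ$ are connected. Hence $L$ is the pullback of a
  family on $Y'$, which we also denote by $L$.

  We claim that $L_y$ is big for all $y\in Y^\circ$. If $b\in\Theta$,
  then $L_y$ is big for almost all $y\in C_b\cap Y^\circ$. Uncountably
  many curves $C_b$ arise in this way. So the set of points $y$ with
  $L_y$ big is not contained in a countable union of proper closed
  analytic subsets of $Y^\circ$. By semicontinuity it contains a point
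  at which all the functions $y\mapsto\dim\HH^0(W_y,L_y^k)$, $k\geq1$,
  attain their minima. The claim follows.

  \smallskip\noindent\emph{Step 6. A relatively big divisor.}
  The family $L$ need not come from a line bundle on $W$. But it does
  define a divisor on a fiber power of $W$. Replacing $L$ by a power,
  we may assume that $n=\min_{y\in Y^\circ}\dim\HH^0(W_y,L_y)$ is
  positive. Let $g\colon P\ra Y$ be the closure of the part over
  $Y^\circ$ in the $n$-th fiber power of $W$ over $Y$. This is a
  variety. If $s_1,\dots,s_n$ is a basis of $\HH^0(W_y,L_y)$, then
  $\det(s_i(w_j))$ is a non-zero section of the big line bundle
  $L_y^{\boxtimes n}$ on $P_y=W_y^n$. Its zero set $D_y$ does not
  depend on the basis.

  Let $U\subset Y'$ be a small ball on which $L$ is induced by a line
  bundle $\cL$. Then $f_*\cL$ has rank $n$. Choose $n$ generically
  independent sections of it and form their determinant on
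  $g^{-1}(U)$. Let $D_U$ be the union of those components of its zero
  set that map onto $U$. For $y$ outside a proper analytic subset of
  $U$, the fiber of $D_U$ over $y$ is $D_y$. This property determines
  $D_U$. So the $D_U$ glue to a closed analytic subset
  $D\subset g^{-1}(Y')$ of pure codimension one.

  Let $\ol{P}$ be the image of $P$ in the $n$-th fiber power of
  $\ol{W}$. Then $P\ra\ol{P}$ is a modification, and the fibers of
  $\ol{P}\ra Y$ have dimension at most $nr=\dim P-2$. Recall that
  $Y\setminus Y'$ is finite. By the Remmert--Stein theorem, the union
  of the components of codimension one of the image of $D$ has
  analytic closure in $\ol{P}$. The preimage of this closure and the
  exceptional locus of $P\ra\ol{P}$ together contain $D$.

  Now let $P'\ra P$ be a resolution that is an isomorphism over
  $Y^\circ$, and let $g'\colon P'\ra Y$ be the projection. We have
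  shown that there is an effective divisor $D'$ on $P'$ that contains
  $D$ over $Y^\circ$. Let $y\in Y^\circ$ be very general. Then the
  restriction of $D'$ to $P_y$ contains $D_y$ and is therefore big.
  Moreover, all the sheaves $g'_*\cO(kD')$ satisfy base change at $y$.
  Choose $k$ such that the linear system of $kD'$ on $P_y$ defines an
  immersion at some point. For $m\gg0$ the sheaf $(g'_*\cO(kD'))(m)$
  is globally generated. Its sections, together with $g'$, define a
  meromorphic map from $P'$ to a projective variety that is an
  immersion at this point. So $P'$ is Moishezon, and so is its image
  $Z$.
\end{proof}

\begin{corollary}
  \label{c:minimal}
  Every variety that is not Moishezon contains a subvariety $Z$ with
  $a(Z)\leq1<\dim Z$.
\end{corollary}

\begin{proof}
  Let $Z$ be a non-Moishezon subvariety of minimal dimension. Then
  $\dim Z\geq2$, and $a(Z)\leq1$ by Theorem~\ref{t:criterion}.
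\end{proof}

Recall that an object of a triangulated category is a \define{strong
  generator} if all objects can be built from it by shifts, finite
sums, summands, and a uniformly bounded number of cones.

\begin{theorem}
  \label{t:main}
  The following conditions on a compact complex manifold $X$ are
  equivalent:
  \begin{enumerate}
  \item
    \label{enum:moishezon}
    $X$ is Moishezon;
  \item
    \label{enum:strong}
    $\Dc(X)$ has a strong generator;
  \item
    \label{enum:saturated}
    $\Dc(X)$ is saturated.
  \end{enumerate}
\end{theorem}

\begin{proof}
  \ref{enum:moishezon} $\Rightarrow$ \ref{enum:strong}
  Let $\pi\colon X'\ra X$ be a modification with $X'$ a projective
  manifold. By GAGA and \cite[Theorem~3.1.4]{BvdB}, $\Dc(X')$ has a
  strong generator. Its image under $R\pi_*$ is a strong generator
  because $R\pi_*L\pi^*$ is isomorphic to the identity.

  \ref{enum:strong} $\Rightarrow$ \ref{enum:saturated}
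  An Ext-finite idempotent-complete triangulated category with a
  strong generator is saturated \cite[Theorem~1.3]{BvdB}.

  \ref{enum:saturated} $\Rightarrow$ \ref{enum:moishezon}
  If $X$ is not Moishezon, then Corollary~\ref{c:minimal} shows that
  Theorem~\ref{t:adim-zero} or Theorem~\ref{t:adim-one} applies.
\end{proof}

\begin{remark}
  The perfect derived category of a smooth and proper dg algebra has a
  strong generator. So Theorem~\ref{t:main} implies the algebraization
  theorem of \cite{TV}. It also shows that $X$ is Moishezon if
  $\Dc(X)$ is equivalent, merely as a triangulated category, to an
  admissible subcategory of the bounded derived category of a smooth
  projective variety. We do not know whether a classical generator
  suffices in \ref{enum:strong}.
\end{remark}

\appendix

\section{Complexes of coherent sheaves}
\label{sec:abelian-version}

In this appendix we prove the conjecture for the category used in
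\cite{BvdB}. The functors are the ones constructed above. But
Lemma~\ref{l:support} concerns $\Dc(X)$ only, so we need different
arguments for their non-representability.

\begin{theorem}
  \label{t:abelian-version}
  Let $X$ be a compact complex manifold. Every cohomological functor
  of finite type on $\D^b(\coh(X))$ is representable if and only if
  $X$ is Moishezon.
\end{theorem}

\begin{proof}
  Let $F\colon\D^b(\coh(X))\ra\Dc(X)$ be the obvious functor. If $X$
  is Moishezon, it is the analytification of a proper algebraic space
  \cite[Theorem~7.3]{Artin}. Then GAGA \cite{Hall} identifies $F$ with
  its algebraic counterpart. The latter is an equivalence for every
  noetherian algebraic space, by \cite[Proposition~2.1]{PS} and the
  comparison theorem for quasi-coherent complexes in
  \cite[Derived Categories of Spaces]{Stacks}. So Theorem~\ref{t:main}
  applies.

  Now assume that $X$ is not Moishezon, and choose $Z$ as in
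  Corollary~\ref{c:minimal}. If $h$ is cohomological of finite type,
  then so is $h\circ F$.

  Suppose first that $a(Z)=1$. In the proof of
  Theorem~\ref{t:adim-one}, add a further small disc
  $\sigma_0\colon\Delta_0\ra W$. Choose it inside the locus where
  $W\ra Z$ is an isomorphism and such that its image in $Z$ is
  disjoint from the images of the other discs. For an arbitrary subset
  $T\subset U_0$ we may put $j(c)=0$ precisely for $c\in T$. By
  \eqref{eq:support}, the values of the resulting functor $h\circ F$
  on the objects $\Sigma^i\bC_x$ determine $T$. So there are
  $2^{|\bR|}$ pairwise non-isomorphic functors of finite type. On the
  other hand, a bounded complex of coherent sheaves is determined by
  countably many matrices of holomorphic functions on members of a
  countable basis of the topology. Hence there are at most $|\bR|$
  representable functors up to isomorphism.

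  Suppose now that $a(Z)=0$. Let $h$ be the functor
  \eqref{eq:h-adim-zero}, and assume that $h\circ F$ is represented by
  an object $P$. We have $h(\Sigma^iG)=0$ for all coherent sheaves $G$
  and all $i>0$. So $P$ has no cohomology in negative degrees, and
  $J=\HH^0(P)$ represents the functor $G\mapsto\omega(p^*G)$ on
  $\coh(X)$. This functor depends only on the image of
  $G\otimes\cO_Z$ in $\cC=\cC(Z)$. Therefore $J$ is an $\cO_Z$-module,
  and it is \define{closed} in the sense that
  $\Hom_{\coh(Z)}(-,J)=\Hom_\cC(-,J)$. Moreover, $J$ represents
  $\omega=\bigoplus_S\omega_S$ on $\cC$. So every object of $\cC$
  embeds into a finite power of $J$.

  A closed sheaf is torsion-free. For a non-zero coherent ideal
  $\mathcal{I}\subset\cO_Z$, the map $J\ra\sHom(\mathcal{I},J)$ is an
  isomorphism in $\cC$. It splits because $J$ is closed, and so it is
  an isomorphism of sheaves. Hence $J$ has depth at least two along
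  the zero set of $\mathcal{I}$. Thus $Z$ has no subvarieties of
  codimension one.

  The category $\cC$ is a rigid abelian tensor category with
  $\End(\cO_Z)=\bC$. The categorical dimensions of its objects are
  their ranks, and $J$ is a tensor generator. By
  \cite[Th\'eor\`eme~7.1 and Corollaire~6.20]{Deligne}, such a
  category is equivalent to $\Rep(\Pi)$ for an affine algebraic group
  $\Pi$ over $\bC$. Since every object embeds into a power of $J$, the
  group $\Pi$ is finite \cite[Proposition~2.20]{DM}. So every object
  is a summand of a power of $J$ and is represented by a closed sheaf.
  In particular, the algebra of functions on $\Pi$ is represented by a
  coherent sheaf of commutative $\cO_Z$-algebras. This sheaf is
  torsion-free and generically \'etale, and its global meromorphic
  sections are constant. The normalization of its analytic spectrum is
  therefore a variety $Z'$, finite over $Z$.

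  Every module in $\Rep(\Pi)$ over the algebra of functions on $\Pi$
  is free. So every coherent sheaf on $Z'$ is free on the complement
  of a proper closed analytic subset. Such a subset has codimension at
  least two. It follows that all reflexive sheaves on $Z'$ are free.

  Apply this to the tangent sheaf. Global vector fields on $Z'$ are
  complete and preserve the regular locus. We obtain
  $Z'_{\mathrm{reg}}\cong\mathbf{G}/\Xi$, where $\mathbf{G}$ is a
  simply connected complex Lie group and $\Xi$ is a discrete subgroup.
  The group $\Xi\cong\pi_1(Z'_{\mathrm{reg}})$ is finitely generated.
  By the Grauert--Remmert extension theorem, a connected finite
  covering of $Z'_{\mathrm{reg}}$ extends to a finite map
  $\nu\colon Z''\ra Z'$ of normal varieties. The reflexive sheaf
  $\nu_*\cO_{Z''}$ is free and has a one-dimensional space of
  sections, so $\nu$ has degree one. Thus $\Xi$ has no non-trivial
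  finite quotient.

  By Ado's theorem, $\mathbf{G}$ has a non-trivial finite-dimensional
  holomorphic representation. By Malcev's theorem the image of $\Xi$
  in it is residually finite, and hence trivial. The matrix
  coefficients then include a non-constant holomorphic function on
  $Z'_{\mathrm{reg}}$. This is impossible because $Z'$ is normal and
  compact. So $h\circ F$ is not representable.
\end{proof}

\end{document}
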